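\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\f}{\varphi}
\newcommand{\db}{\bar\partial}
\newcommand{\hQ}{\widehat Q}
\newcommand{\gw}{e^{-m|z|^2}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We determine asymptotically the individual eigenvalues and eigenfunctions of the localization operator with Gaussian window on the dilates $R\Omega$ of an arbitrary bounded convex planar domain, polygons included. If $k/R^2$ tends to a positive number different from $|\Omega|$, the $k$-th eigenvalue is simple, and we compute its exponentially small distance from $\{0,1\}$ up to a factor $1+o(1)$. The spectrogram of the $k$-th eigenfunction is a Gaussian ridge along the free boundary of an obstacle problem. In the ring between this curve and $\partial\Omega$ its decay is also found up to a factor $1+o(1)$, and the ring surrounds exactly $k-1$ of its zeros. These results extend to Lipschitz Jordan domains as long as the free boundary is a single analytic curve.

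For fixed $k$, the eigenfunctions of a convex domain approach squeezed Hermite functions centered at the maximum point of the torsion function.
\end{abstract}

\title[Localization Operators on Large Domains]{Shape and Decay of the Eigenfunctions of Localization Operators on Large Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Localization operators were brought into signal analysis by I.~Daubechies \cite{Dau}, as a way to extract the part of a signal that lives in a given region of the time-frequency plane. We recall the definition. Let $\f(t)=2^{1/4}e^{-\pi t^2}$ and identify $(x,\omega)\in\bR^2$ with $z=x-i\omega\in\bC$. Set $\pi(z)\f(t)=e^{2\pi i\omega t}\f(t-x)$. The short-time Fourier transform of $f\in L^2(\bR)$ is $V_\f f(z)=\langle f,\pi(z)\f\rangle$, and the localization operator of a bounded open set $\Omega$ is
\[
A_\Omega f=\int_\Omega V_\f f(z)\,\pi(z)\f\,dA(z).
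\]
We study $A_{R\Omega}$ as $R\to\infty$. Let $1>\lambda_1\geq\lambda_2\geq\dots>0$ be its eigenvalues and $f_1,f_2,\dots$ orthonormal eigenfunctions. The rescaled spectrogram
\[
\rho_k(z)=R^2|V_\f f_k(Rz)|^2
\]
is a probability density on $\bC$.

For a disc centered at the origin, the $f_k$ are the Hermite functions and the $\lambda_k$ are incomplete gamma functions \cite{Dau}. For other domains much less is known. Bastianoni, Cordero and Nicola \cite{BCN} proved, for wide classes of symbols and windows, that eigenfunctions with non-zero eigenvalue are Schwartz functions. The average of the first $R^2|\Omega|$ spectrograms becomes uniform on $\Omega$ \cite{AGR}, and for smooth domains the profile of the eigenvalues in the plunge region $k=R^2|\Omega|+O(R)$ is known \cite{Old,CG}. Away from that region, the results are on the logarithmic scale. For the unit square, Kulikov \cite{Kul} proved that $-\log(1-\lambda_k)$ is comparable to $(R-\sqrt k)^2$ when $k<R^2-R^{1.98}$. On compact complex manifolds, Finski \cite{Fin} described the distribution of the logarithms of the small eigenvalues of Toeplitz operators by means of plurisubharmonic envelopes. The inverse problem of recovering the domain from an eigenfunction is studied in \cite{AD,Ram}.

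These results do not say where an individual eigenfunction lives, at what rate it decays, or whether its eigenvalue is simple. Our aim is to answer these questions.

The answer involves an obstacle problem. Throughout, $\Omega$ is a bounded Lipschitz Jordan domain. Fix $a>0$, $a\neq|\Omega|$, and put
\[
S=\Omega\ \text{ if }a<|\Omega|,\qquad S=\bC\setminus\overline\Omega\ \text{ if }a>|\Omega|,\qquad H=\bC\setminus\overline S .
\]
For $c>0$ let $w$ be the continuous function on $\bC$ such that
\begin{equation}\label{obst}
w=c\ \text{ on }\overline H,\qquad w\geq0,\qquad \Delta w=4\chi_{\{w>0\}}\ \text{ in }S,
\end{equation}
and such that $G=S\cap\{w>0\}$ is bounded. We take the unique $c=c(a)$ for which $|G|=|a-|\Omega||$, and set $K=\{w=0\}$, $\Gamma=\partial K$. We call $a$ \emph{regular} if $\Gamma$ is an analytic Jordan curve and $G$ is the ring between $\Gamma$ and $\partial\Omega$. Then $\Gamma$ encloses area $a$. \emph{If $\Omega$ is convex, every $a\neq|\Omega|$ is regular} (Proposition \ref{convex}).

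For regular $a$, let $\Phi$ map $G$ conformally onto an annulus $\{1<|\xi|<q\}$, inner boundary to inner boundary, and let $\theta=\arg\Phi$. On the two boundary curves we consider the functions of $\theta$
\[
N_\Gamma=\frac{ds}{d\theta}\ \text{ on }\Gamma,\qquad N_\Omega=\Big|\frac{\partial w}{\partial\log|\Phi|}\Big|\ \text{ on }\partial\Omega .
\]
The second one exists as an $L^1$ limit (Lemma \ref{layer}), and equals $|\nabla w|\,ds/d\theta$ for smooth $\Omega$. Let $M_\Gamma$ and $M_\Omega$ be their geometric means, $M=\exp\frac1{2\pi}\int\log N\,d\theta$. Let $U$ be the harmonic function in $G$ given by the Poisson integral of the boundary data $\log(N_\Gamma/M_\Gamma)$ and $\log(N_\Omega/M_\Omega)$.

\begin{theorem}\label{main}
Let $a$ be an interior point of the set of regular values. Let $R\to\infty$ and $k/R^2\to a$, and denote by $w_R,c_R,\Gamma_R$ the objects associated with the value $k/R^2$. Then $\lambda_k$ is simple for large $R$, and the following hold.
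\begin{itemize}
\item[(i)] The eigenvalue satisfies
\[
\frac{\sqrt2\,M_\Gamma}{\pi M_\Omega}\,\frac{e^{-\pi R^2c_R}}{R}\,(1+o(1))=\begin{cases}1-\lambda_k&\text{if }a<|\Omega|,\\ \lambda_k&\text{if }a>|\Omega|.\end{cases}
\]
\item[(ii)] If $b$ is bounded and continuous on $\bC$, and $b=1/(2\pi N_\Gamma)$ on $\Gamma$, then
\[
\big\|\rho_k-\sqrt2\,R\,b\,e^{-2\pi R^2\dist(\cdot,\Gamma_R)^2}\big\|_{L^1(\bC)}\to0 .
\]
In particular, $\rho_k\,dA$ converges weakly to the measure $d\theta/2\pi$ on $\Gamma$.
\item[(iii)] Uniformly on $\bC$ we have $\rho_k\leq e^{-\pi R^2(w-o(1))}$, and locally uniformly in $G$
\[
\rho_k=\frac{M_\Gamma R}{\sqrt2\,\pi}\,\Big|\frac{\Phi'}{\Phi}\Big|^2e^{U-\pi R^2w_R}\,(1+o(1)).
\]
\item[(iv)] Fix a Jordan curve in $G$ that separates $\Gamma$ from $\partial\Omega$. For large $R$ it encloses exactly $k-1$ zeros of $V_\f f_k(R\,\cdot)$, counted with multiplicity.
\end{itemize}
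\end{theorem}

No averaging in $k$ is involved. For the unit disc and $a=\pi r^2$ one finds $c=1-r^2+r^2\log r^2$, $M_\Gamma=r$, $M_\Omega=2|1-r^2|$ and $U=0$, so that (i) and (iii) agree with Daubechies' formulas. For the square, (i) turns the estimate of \cite{Kul} into an asymptotic formula for $1-\lambda_k$ itself, in the range $k/R^2\to a\in(0,1)$.

Our second result concerns the best concentrated signals. Let $\Omega$ be convex and let $v$ be its torsion function: $\Delta v=-4$ in $\Omega$, $v=0$ on $\partial\Omega$. It has a unique maximum point, which is non-degenerate (see Section 4). Translating $\Omega$ amounts to a time-frequency shift of the eigenfunctions, so we assume that this point is the origin. Then
\[
v(z)=c-w_0(z)+O(|z|^3),\qquad w_0(z)=|z|^2-\operatorname{Re}(\kappa z^2),\qquad|\kappa|<1 .
\]
Let $\Phi$ now map $\Omega$ conformally onto the unit disc, with $\Phi(0)=0$ and $\Phi'(0)=1/r>0$, and define $M_\Omega$ as above, with $w=c-v$. Let $h_j$ be the monic orthogonal polynomials in $L^2(e^{-w_0}dA)$.

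\begin{theorem}\label{first}
Let $\Omega$ be convex and let $k\geq1$ be fixed. As $R\to\infty$,
\[
1-\lambda_k=\frac{2r^{2k}(1-|\kappa|^2)^{k-1/2}}{M_\Omega\,(k-1)!}\,(\pi R^2)^{k-1}e^{-\pi R^2c}\,(1+o(1)).
\]
After a choice of phases, $f_k$ converges in $L^2(\bR)$ to a function whose Bargmann transform is a multiple of $h_{k-1}(\sqrt\pi z)e^{\pi\kappa z^2/2}$. If $\kappa=0$, as for the square, the limit is the Hermite function of order $k-1$.
\end{theorem}

Several ideas in the proofs come from the theory of orthogonal polynomials. Gaussian ridges along a free boundary, and their analysis by Cauchy's theorem on a family of nearby curves, are due to Hedenmalm and Wennman \cite{HW}. Szeg\H o functions on multiply connected domains go back to Widom \cite{Wid}, and quasiconformal reflection was used for Bergman polynomials on domains with corners in \cite{Sty}. Related obstacle problems arise for the constrained Ginibre ensemble \cite{ASZ}, and Coulomb gases with a ring-shaped gap are analyzed in \cite{ACC,AC}. The exponent $c(a)$ is the planar counterpart of the envelope description in \cite{Fin}. Theorem \ref{first} is an analogue of the asymptotics for the Dirichlet--Pauli operator in \cite{BLRS}. What we add is a sharp two-sided estimate at the rough edge $\partial\Omega$, and a dimension count which identifies the index $k$ exactly.

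The paper is organized as follows. Section 2 collects facts on the obstacle problem and some analytic tools. In Section 3 we reduce the eigenvalue problem to Laurent series on the annulus and prove Theorem \ref{main}. Section 4 contains the proof of Theorem \ref{first}. We do not treat the transition regimes $k/R^2\to|\Omega|$, $k/R^2\to\infty$ and $1\ll k\ll R^2$. It would also be interesting to describe the eigenfunctions of a non-convex domain after the free boundary has split into several curves.

\section{Preliminaries}

\textbf{Notation.} We put $m=\pi R^2$. We write $dA$ for area, $ds$ for arc length, and $\partial,\db$ for the Wirtinger derivatives. The constants $C$ and the terms $o(1)$, $R\to\infty$, are uniform in the functions to which an estimate is applied. In Sections 2 and 3 we keep the setting of Theorem \ref{main}. Objects with the subscript $R$ belong to the value $k/R^2$, and those without it to the limit $a$.

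\subsection{The Fock Space}
Let $\cF_m$ be the space of entire functions in $L^2(\gw dA)$, and let $B$ be the Bargmann transform \cite[Section 3.4]{Gro}. The map $f\mapsto F$, $F(z)=R\,Bf(Rz)$, is unitary from $L^2(\bR)$ onto $\cF_m$, and $|F(z)|^2\gw=R^2|V_\f f(Rz)|^2$. Hence $(1-\lambda_l)/\lambda_l$ is the $l$-th min-max value, in increasing order, of
\begin{equation}\label{ray}
\int_{\bC\setminus\Omega}|F|^2\gw dA\Big/\int_\Omega|F|^2\gw dA,\qquad F\in\cF_m\setminus\{0\}.
\end{equation}
We denote by $F_l$ the image of $f_l$.

\subsection{The Obstacle Problem}
We use the following classical facts \cite{Caf,KN}. Problem \eqref{obst} has a unique solution $w=w^c$, which lies in $C^{1,1}_{loc}(S)$, and $\Gamma$ has zero area. Near a point of $\Gamma$ where $K$ has positive density, $\Gamma$ is an analytic arc.

By the maximum principle $w<c$ in $S$. It follows that $|z|^2-w$ is subharmonic on $\bC$ and harmonic in $G$. In particular $w\in W^{1,2}_{loc}(\bC)$. The maximum principle also gives, for $c'<c$ and small $h\in\bC$,
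\[
w^{c'}\leq w^c\leq w^{c'}+c-c',\qquad w^{c'}\leq w^c(\cdot+h).
\]
Moreover, if $w\leq r^2$ on a disc $\{|z-z_0|\leq r\}\subset S$, then $w\leq|z-z_0|^2$ there, so $w(z_0)=0$. Thus, as $c'\to c$, compact subsets of $\{w^c>0\}$ and of the interior of $\{w^c=0\}$ are eventually contained in the corresponding sets for $c'$. Consequently $|G|$ is continuous in $c$, and it is strictly increasing while $K\neq\emptyset$. It tends to $0$ as $c\to0$ and to $|S|$ as $c\to\infty$. So $c(a)$ is well defined and continuous, and $w_R\to w$ uniformly.

\begin{proposition}\label{convex}
If $\Omega$ is convex, every $a\neq|\Omega|$ is regular. If $\Omega$ is star-shaped with respect to every point of a disc, every $a>|\Omega|$ is regular.
\end{proposition}
\begin{proof}
Let $a>|\Omega|$, let $\Omega$ be star-shaped with respect to every point of an open disc, and let $z_0$ be a point of that disc. For $t>1$ put $w_t(z)=w(z_0+t(z-z_0))$. The bounded open set $\{w_t>w\}$ lies in $S$, and there $\Delta w_t=4t^2\geq\Delta w$. Hence it is empty. So $\{w>0\}$ is star-shaped with respect to every point of the disc, and is therefore a Lipschitz Jordan domain. Thus $K$ has positive density along $\Gamma$, and $\Gamma$ is analytic.

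Let $a<|\Omega|$. We use a theorem of Friedman and Phillips \cite{FP} (see also \cite{DM}): for a smooth bounded convex planar domain and a constant boundary value, the coincidence set $\{w=0\}$ of the obstacle problem is convex. Take smooth strictly convex domains $\Omega_n$ decreasing to $\overline\Omega$, and let $w_n$ be the solutions with the same $c$. Let $x$ be the distance from a supporting line of $\Omega_n$, and $L=\operatorname{diam}\Omega_1$. Comparison gives $w_n\geq c-2x(L-x)$, so $w_n\to c$ uniformly on $\partial\Omega$. By comparison again, $w_n$ increases to $w$. Hence $K=\bigcap_n\{w_n=0\}$ is convex. Since $|K|=a>0$, it has positive density along $\Gamma$, and we conclude as before.
\end{proof}

\begin{lemma}\label{cont}
For large $R$, the restriction of $w_R$ to $G_R$ continues analytically across $\Gamma_R$ to a fixed neighborhood of $\Gamma$. There the continuation is $\widetilde w_R=2s_R^2$, where $s_R$ converges with all its derivatives, and $s_R=d_R(1+O(d_R))$, with $d_R$ the signed distance from $\Gamma_R$.
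\end{lemma}
\begin{proof}
The function $\Sigma_R=\bar z-\partial w_R$ is holomorphic in $G_R$ and equals $\bar z$ on $\Gamma_R$. By interior estimates it converges locally uniformly in $S$. Let $\phi_R$ be normalized Riemann maps from the unit disc onto the side of $\Gamma_R$, in the Riemann sphere, that contains $\partial\Omega$. By the kernel theorem they converge locally uniformly to the corresponding map $\phi$ for $\Gamma$.

For $r<1$ close to $1$ and $R$ large, $\phi_R$ maps $\{r<|\zeta|<1\}$ into $G_R$ and into a fixed compact subset of $S$. So the formula $\phi_R(1/\bar\zeta)=\overline{\Sigma_R(\phi_R(\zeta))}$ continues $\phi_R$ to $\{r<|\zeta|<1/r\}$, and the continuations converge by Vitali's theorem. Since $\Gamma$ is analytic, $\phi$ is univalent near the unit circle. Hence the $\phi_R$ are univalent in a fixed neighborhood of the circle. The same formula now continues $\Sigma_R$ to a fixed neighborhood of $\Gamma$, with uniform convergence. Integration gives $\widetilde w_R$. It vanishes on $\Gamma_R$ with its gradient, and $\Delta\widetilde w_R=4$, which yields the last assertions.
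\end{proof}

\subsection{Weighted Estimates}
Put $\psi=m(|z|^2-w_R)$ and $\|u\|_\psi^2=\int_\bC|u|^2e^{-\psi}dA$.

\begin{lemma}\label{gap}
If $F\in\cF_m$ and $\int_S|F|^2\gw dA+e^{mc_R}\int_H|F|^2\gw dA\leq1$, then $|F|^2\gw\leq e^{-m(w-o(1))}$ uniformly on $\bC$.
\end{lemma}
\begin{proof}
The sub-mean value inequality gives
\[
|F(z)|^2\gw\leq Cm\int_{|\zeta-z|<m^{-1/2}}|F(\zeta)|^2e^{-m|\zeta|^2}dA(\zeta).
\]
This proves the claim outside any neighborhood of $\overline G$. Take any sequence of such functions with $m\to\infty$, and let $u$ be the upper regularization of $\limsup m^{-1}\log|F|^2$. It is subharmonic or identically $-\infty$, with $u\leq|z|^2$ on $\bC$ and $u\leq|z|^2-c$ on $H$. The last bound persists on $\partial\Omega$, because a connected set is non-thin at the points of its closure \cite[Section 3.8]{Ran}. The maximum principle in $G$ gives $u\leq|z|^2-w$ everywhere. Hartogs' lemma \cite[Section 3.4]{Ran} concludes the proof.
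\end{proof}

\begin{lemma}\label{dbar}
Let $r_1,r_2\in L^2(e^{-\psi}dA)$ vanish outside $O=H\cup\operatorname{int}K_R$. There is $u$, depending linearly on $(r_1,r_2)$, such that
\[
\db u=r_1+(\partial-m\bar z)r_2\ \text{ on }\bC,\qquad\|u\|_\psi^2\leq m^{-1}\|r_1\|^2_\psi+\|r_2\|^2_\psi .
\]
\end{lemma}
\begin{proof}
This is H\"ormander's argument \cite[Section 4.2]{Hor}. By density we may assume that $r_1,r_2\in C_c^\infty(O)$. In $O$ the function $\psi-m|z|^2$ is locally constant. The mollifications of $\psi$ are subharmonic, converge uniformly, and keep this property near the supports. Taking weak limits, we may thus assume that $\psi$ is smooth. With $\db^*=-(\partial-\partial\psi)$ and $\phi\in C_c^\infty(\bC)$,
\[
\|\db^*\phi\|_\psi^2=\|\db\phi\|_\psi^2+\int|\phi|^2\,\partial\db\psi\,e^{-\psi}dA\geq\|\db\phi\|_\psi^2+m\int_O|\phi|^2e^{-\psi}dA .
\]
Hence $|\langle r_1,\phi\rangle_\psi-\langle r_2,\db\phi\rangle_\psi|^2\leq(m^{-1}\|r_1\|_\psi^2+\|r_2\|_\psi^2)\|\db^*\phi\|^2_\psi$, and a solution exists by duality. The solution of minimal norm is linear in the data.
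\end{proof}

\subsection{The Boundary Layer}\label{bl}
In $G$, near $\partial\Omega$, we use the conformal coordinates $(t,\theta)$, where $t$ is the distance of $\log|\Phi|$ from its value on $\partial\Omega$. Fix a small $\eta>0$ and let $G'=\{0<t<\eta\}$.

\begin{lemma}\label{refl}
There is a sense-reversing bi-Lipschitz involution $z\mapsto z^*$ of a neighborhood of $\partial\Omega$ which fixes $\partial\Omega$ pointwise, and whose dilatation $\mu=|\partial z^*|/|\db z^*|$ satisfies $\sup\mu<1$ and $\lim_{t\to0}\mu(t,\theta)=0$ for almost every $\theta$.
\end{lemma}
\begin{proof}
Since $\partial\Omega$ is a quasicircle, we can use the construction in \cite[Chapter IV]{Ahl}. Send a point of $\partial\Omega$ to $\infty$ by a M\"obius map, and map the two sides conformally onto half-planes. Extend the quasisymmetric welding homeomorphism $h$ by the Beurling--Ahlfors formula
\[
x+iy\mapsto\int_0^1\Big(\frac{h(x+sy)+h(x-sy)}2+i\big(h(x+sy)-h(x-sy)\big)\Big)ds .
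\]
This extension is bi-Lipschitz for the hyperbolic metric, and the reflection it induces is bi-Lipschitz for the Euclidean metric \cite{Ahl}. It remains so near $\partial\Omega$ when the M\"obius map is undone. As $\partial\Omega$ is rectifiable, $0<h'<\infty$ almost everywhere by the theorem of F.\ and M.\ Riesz \cite[Section 6.3]{Pom}. At such a point $x_0$, the formula shows that the differential of the extension tends non-tangentially to $h'(x_0)$ times the identity. Finally, by Schwarz reflection the curves $\theta=\mathrm{const}$ meet the boundary of the half-plane orthogonally.
\end{proof}

Let $V_R=c_R-w_R$ and $V=c-w$, and let $\nabla$ denote the gradient in $(t,\theta)$. Fix a smooth function $0\leq\chi(t)\leq1$, equal to $1$ near $0$ and to $0$ for $t\geq\eta/2$. Functions on $G'$ are extended by zero for $t\geq\eta$.

\begin{lemma}\label{layer}
The limit $N=N_\Omega=\lim_{t\to0}\partial_tV(t,\cdot)$ exists in $L^1(d\theta)$ and is bounded below by a positive constant. After the substitution $t=\tau/m$,
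\begin{equation}\label{l1}
e^{-mV_R}\to e^{-\tau N},\qquad\chi|\nabla V_R|^2e^{-mV_R}\to N^2e^{-\tau N}\qquad\text{in }L^1(d\tau\,d\theta).
\end{equation}
Moreover, with $\delta=z-z^*$,
\begin{equation}\label{l2}
m^2\int_{G'}|\delta|^2e^{-mV_R}\,dt\,d\theta\to0,\qquad m\int_{G'}|\delta|^2e^{-mV_R}\,dA\to0 .
\end{equation}
\end{lemma}
\begin{proof}
In $G'$ we have $-(\partial_t^2+\partial_\theta^2)V=y$, where $y=4|\partial_tz|^2\in L^1(dt\,d\theta)$. So $V$ is the Green potential of $y$ on the half-cylinder $t>0$, plus a function that is harmonic across $t=0$. If $P_s$ is the Poisson kernel with Fourier coefficients $e^{-s|n|}$, the $t$-derivative of this potential is
\[
\frac12\int_0^\eta\big(\operatorname{sgn}(s-t)P_{|s-t|}+P_{s+t}\big)*y(s,\cdot)\,ds .
\]
It converges in $L^1(d\theta)$ as $t\to0$, by dominated convergence. Thus $N$ exists.

The difference $V_R-V$ is harmonic, vanishes at $t=0$ and tends to $0$ uniformly. By reflection, its gradient tends to $0$ uniformly in $G'$. By superharmonicity $V,V_R\geq t/C$ in $G'$, and so $N\geq1/C$. For $t=\tau/m$ we obtain $mV_R\to\tau N$ and $\partial_tV_R\to N$, locally in measure. Dominated convergence gives the first limit in \eqref{l1}.

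Testing the equation for $V_R$ with $\chi(1-e^{-mV_R})$ gives
\begin{align*}
m\iint\chi|\nabla V_R|^2e^{-mV_R}\,dt\,d\theta&=\iint(1-e^{-mV_R})(\chi y-\chi'\partial_tV_R)\,dt\,d\theta\\
&\to\iint(\chi y-\chi'\partial_tV)\,dt\,d\theta=\int N\,d\theta .
\end{align*}
This is the integral of $N^2e^{-\tau N}$. The smaller functions $\chi(\partial_tV_R)^2e^{-mV_R}$ converge to $N^2e^{-\tau N}$ locally in measure, so the lemmas of Fatou and Scheff\'e give the second limit in \eqref{l1}.

We have $|\delta|\leq C\dist(z,\partial\Omega)$. Comparing $V_R$ with the torsion function of the largest disc in $G_R$ centered at $z$, we get $|\delta|^2\leq CV_R$ in $G'$. Thus $m|\delta|^2e^{-mV_R}\leq Ce^{-mt/C}$, which proves the second limit in \eqref{l2}. For almost every $\theta$, $\partial_tz$ has a finite limit as $t\to0$ \cite[Section 6.3]{Pom}. Then $|\delta|=O(t)$, so $m|\delta|^2\to0$ for fixed $\tau$. Dominated convergence in $(\tau,\theta)$ proves the first limit.
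\end{proof}

\section{Main Results}

We divide entire functions by a model function on $G$ and expand the quotient in a Laurent series. We shall see that both integrals in \eqref{ray} are asymptotically diagonal in the Laurent coefficients of bounded index.

\subsection{Estimates at the Two Edges}
The index $\sigma=0$ refers to the inner edge of $G$, and $\sigma=1$ to the outer one. Let $X_0$ and $X_1$ be the bounded and the unbounded component of $\bC\setminus G$. One of them is $K$ and the other is $\overline H$. Accordingly we write $N_\sigma,M_\sigma$ for $N_\Gamma,M_\Gamma$ or $N_\Omega,M_\Omega$. Consider the collars
\[
\cC_\sigma=\{\xi:\ |\log|\xi|-\sigma\log q|<\eta\},\qquad G_\sigma=\{z\in G:\ \Phi(z)\in\cC_\sigma\}.
\]
We take $\eta<\frac14\log q$, and so small that $\Phi^{-1}$ extends conformally to the closed collar corresponding to $\Gamma$, with values in the neighborhood of Lemma \ref{cont}. For a function $p$ on $\cC_\sigma$, let $|p|_\sigma$ be its supremum norm, and $\|p\|_\sigma$ its norm in $L^2(d\theta/2\pi)$ on the circle $|\xi|=q^\sigma$. Put
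\[
(Y_\sigma,Z_\sigma)=\begin{cases}\big(K\cup G_\sigma,\ \sqrt{\pi/(2m)}\,\big)&\text{if }X_\sigma=K,\\ \big(H,\ e^{-mc_R}/m\big)&\text{if }X_\sigma=\overline H,\end{cases}
\]
and
\[
Q_\sigma(F)=\frac{M_\sigma}{2\pi Z_\sigma}\int_{Y_\sigma}|F|^2\gw dA .
\]

The function $|z|^2-\widetilde w_R$ is harmonic in $G$ and near $\Gamma$, and
\[
\frac m{2\pi i}\oint_{\Gamma_R}(\bar z-\partial\widetilde w_R)\,dz=\frac m{2\pi i}\oint_{\Gamma_R}\bar z\,dz=\frac m\pi\cdot\frac k{R^2}=k .
\]
So there is a single-valued holomorphic function $E$ on this ring, with winding number $k$, such that $|E|^2=e^{m(|z|^2-\widetilde w_R)}$.

Let $\ell_\sigma=\log(N_\sigma/M_\sigma)$ and let $\ell_{\sigma,n}$ be its Fej\'er means. They converge to $\ell_\sigma$ almost everywhere and in $L^1$, and they are uniformly bounded below. By Jensen's inequality, $e^{\ell_{\sigma,n}}$ is at most the Fej\'er mean of $e^{\ell_\sigma}\in L^1$. Hence
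\begin{equation}\label{fejer}
e^{\pm(\ell_{\sigma,n}-\ell_\sigma)}\to1\quad\text{in }L^1(d\theta),\qquad n\to\infty .
\end{equation}
Both $\ell_{0,n}$ and $\ell_{1,n}$ have mean zero. So there is a function $D_n$, the exponential of a Laurent polynomial, with $\log|D_n|^2=\ell_{\sigma,n}$ on $|\xi|=q^\sigma$ for $\sigma=0,1$. We have $|D_n(\Phi)|^2\to e^U$ locally uniformly in $G$. Our model function is
\[
\Psi=E\,D_n(\Phi)\,\Phi'/\Phi .
\]
It has no zeros in $G$, and its winding number is $k-1$. For $F$ holomorphic in $G$ we write
\[
F=\Psi\,g_F(\Phi),\qquad g_F(\xi)=\sum_{i\in\mathbb Z}g_i\xi^i .
\]
For $\gamma$ holomorphic in $\cC_\sigma$, let $[g_F,\gamma]$ be the constant Laurent coefficient of $g_F\gamma$.

\begin{proposition}\label{edge}
If $n=n(R)$ tends to infinity slowly enough, the following hold for $\sigma=0,1$ and all bounded holomorphic functions $\gamma,p$ on $\cC_\sigma$.
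\begin{itemize}
\item[(a)] If $F$ is holomorphic in $X_\sigma\cup G$, then
\[
|[g_F,\gamma]|^2\leq\big(\|\gamma\|_\sigma^2+o(1)|\gamma|_\sigma^2\big)Q_\sigma(F).
\]
\item[(b)] There are functions $\Psi_p$ on $X_\sigma\cup G_\sigma$, with bounded support, and $u_p$ on $\bC$, both linear in $p$, such that $\Psi_p=\Psi\,p(\Phi)$ in $G_\sigma$, $u_p$ is holomorphic off $X_\sigma$, $\Psi_p-u_p$ is holomorphic in $X_\sigma\cup G_\sigma$, and
\[
Q_\sigma(\Psi_p)\leq\|p\|_\sigma^2+o(1)|p|_\sigma^2,\qquad m\|u_p\|_\psi^2\leq o(1)|p|_\sigma^2 .
\]
\item[(c)] If $X_\sigma=K$ and $p=1$, then
\[
\frac{M_\sigma}{2\pi Z_\sigma}|\Psi_p|^2\gw\chi_{Y_\sigma}-\sqrt2\,R\,b\,e^{-2m\dist(\cdot,\Gamma_R)^2}\to0\quad\text{in }L^1(\bC).
\]
\end{itemize}
\end{proposition}
\begin{proof}
We first fix $n$, write $D=D_n$, and drop the index $\sigma$ from $N,Y,Z$. We shall prove the bound on $u_p$ and the estimates
\begin{align}
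|[g_F,\gamma]|^2&\leq\frac1{4\pi^2Z}\Big(\int\frac{|\gamma|^2N}{|D|^2}\,d\theta+o(1)|\gamma|_\sigma^2\Big)\int_Y|F|^2\gw dA,\label{A}\\
\int_Y|\Psi_p|^2\gw dA&\leq Z\Big(\int\frac{|pD|^2}N\,d\theta+o(1)|p|_\sigma^2\Big),\label{B}
\end{align}
where the integrals in $\theta$ are over $|\xi|=q^\sigma$. There $|D|^2/N=e^{\ell_{\sigma,n}-\ell_\sigma}/M_\sigma$, so (a) and (b) then follow from \eqref{fejer} by a diagonal argument. The limits below are uniform for $|p|_\sigma,|\gamma|_\sigma\leq1$, because these functions are uniformly Lipschitz on smaller collars.

\smallskip
\emph{The edge $\Gamma$.} By Lemma \ref{cont}, the measures $Z^{-1}e^{-2ms_R^2}dA$ on $\Phi^{-1}(\cC_\sigma)$ converge weakly to $ds=N\,d\theta$ on $\Gamma$. Also $|E|^2\gw=e^{-2ms_R^2}$, and $|\Phi'/\Phi|=1/N$ on $\Gamma$. For all $x$ in a fixed small interval around $0$, Cauchy's theorem gives
\[
[g_F,\gamma]=\frac1{2\pi i}\oint_{\{s_R=x\}}\frac\gamma D(\Phi)\,\frac FE\,dz .
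\]
Average over $x$ with the weight $e^{-2mx^2}$, whose integral is $Z(1+o(1))$. By the coarea formula,
\[
|[g_F,\gamma]|\leq\frac{1+o(1)}{2\pi Z}\int_{\Phi^{-1}(\cC_\sigma)}\Big|\frac\gamma D(\Phi)\Big|\,\Big|\frac FE\Big|\,|\operatorname{grad}s_R|\,e^{-2ms_R^2}dA .
\]
Since $|\operatorname{grad}s_R|=1$ on $\Gamma_R$, the Cauchy--Schwarz inequality yields \eqref{A}.

Let $\Psi_p=\chi_1\Psi\,p(\Phi)$, where the fixed smooth cutoff $0\leq\chi_1\leq1$ equals $1$ in $G_\sigma$ and near $\Gamma$, and its support meets $K$ in a compact subset of $\Phi^{-1}(\cC_\sigma)$. The weak convergence above gives \eqref{B}. The function $r_1=\db\Psi_p$ is supported in a fixed compact subset of $\operatorname{int}K$, on which $w_R=0$ and $|s_R|\geq1/C$. Thus $\|r_1\|_\psi\leq Ce^{-m/C}|p|_\sigma$, and Lemma \ref{dbar} with $r_2=0$ provides $u_p$.

Finally, $Z^{-1}=\sqrt2R$ and $s_R=d_R(1+O(d_R))$. Hence, for fixed $n$, the $L^1$ norm in (c) tends to $\frac1{2\pi}\int|e^{\ell_{\sigma,n}-\ell_\sigma}-1|\,d\theta$. So (c) follows from the same diagonal argument.

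\smallskip
\emph{The edge $\partial\Omega$.} Here $G_\sigma=G'$. Let $H'\subset H$ be its reflection. We give a point $z\in H'$ the coordinates $(t,\theta)$ of $z^*$, and on $H'$ the symbol $V_R$ means $V_R(z^*)$. Extend $\Phi$ and $E$ to $H'$ by
\[
\Phi(z)=q^{2\sigma}\big/\,\overline{\Phi(z^*)},\qquad E(z)=E(z^*)\exp\Big(m\big(\overline{z^*}\delta+\tfrac12|\delta|^2-V_R\big)\Big).
\]
The extended functions are bounded. They are of class $W^{1,2}$ across $\partial\Omega$, since $E,\Phi,V_R\in W^{1,2}(G')$, the reflection is bi-Lipschitz and the traces agree. In $G'$ we have $|E|^2=e^\psi$ and $dE=mE(\bar z+\partial V_R)\,dz$. Hence, on $H'$,
\begin{equation}\label{dE}
|E|^2e^{-\psi}=e^{-mV_R},\qquad dE=mE\Big(\bar z\,dz-(\db V_R)(z^*)\,d\overline{z^*}+\beta\Big),
\end{equation}
where $\beta$ is a $1$-form with $|\beta|\leq C|\delta|$. With $J=(1-\mu^2)^{-1}$ we also have, on $H'$, $|\db\Phi|=\mu|\partial\Phi|$ and
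\begin{equation}\label{jac}
|\partial\Phi/\Phi|^2dA=J\,dt\,d\theta,\qquad4|(\db V_R)(z^*)|^2\,|\partial\overline{z^*}|^2dA=J|\nabla V_R|^2dt\,d\theta .
\end{equation}
For $t=\tau/m$, Lemma \ref{refl} gives $\mu\to0$ and $J\to1$, boundedly and almost everywhere. Let $\chi$ be equal to $\chi(t)$ on $H'$, to $1$ on $G'$, and to $0$ on the rest of $H$.

To prove \eqref{A}, put $W=\chi\,(\gamma/D)(\Phi)\,\overline Ee^{-\psi}$. This function is $W^{1,2}$ across $\partial\Omega$, and in $G'$ it equals the holomorphic function $(\gamma/D)(\Phi)/E$. By Stokes' theorem,
\[
|[g_F,\gamma]|=\frac1{2\pi}\Big|\oint FW\,dz\Big|=\frac1\pi\Big|\int_{H'}F\,\db W\,dA\Big| ,
\]
where the contour lies in $G'$. On $H'$ we have $\db(\overline Ee^{-\psi})=e^{-\psi}\,\overline{(\partial-m\bar z)E}$. So by \eqref{dE}
\[
|\db W|e^{\psi/2}\leq e^{-mV_R/2}\Big(m\chi\Big|\frac\gamma D(\Phi)\Big|\,|(\db V_R)(z^*)|\,|\partial\overline{z^*}|+C|\gamma|_\sigma\big(m|\delta|+|\partial\Phi|\big)\Big).
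\]
Using \eqref{jac}, \eqref{l1} and the second limit in \eqref{l2}, we get
\[
\int_{H'}|\db W|^2e^\psi dA\leq\frac m4\Big(\int\frac{|\gamma|^2N}{|D|^2}\,d\theta+o(1)|\gamma|^2_\sigma\Big).
\]
Since $e^{-\psi}=e^{mc_R}\gw$ on $H$, the Cauchy--Schwarz inequality gives \eqref{A}.

For (b), consider the closed $1$-form $\alpha=(pD)(\Phi)\,d\Phi/\Phi$, which has $L^2$ coefficients. Define $\Psi_p$ and $r_2$ by
\[
\chi E\alpha=\Psi_p\,dz+r_2\,d\bar z .
\]
In $G'$ we have $\Psi_p=\Psi\,p(\Phi)$ and $r_2=0$. On $H'$,
\[
|\Psi_p|^2e^{-\psi}dA=\chi^2|(pD)(\Phi)|^2e^{-mV_R}J\,dt\,d\theta,\qquad|r_2|=\mu|\Psi_p| .
\]
So \eqref{l1} gives \eqref{B}, and also $m\|r_2\|_\psi^2\leq o(1)|p|_\sigma^2$. As $\alpha$ is closed, we have $\db\Psi_p=r_1+(\partial-m\bar z)r_2$ in the sense of distributions, where
\[
r_1\,d\bar z\wedge dz=\big(d(\chi E)-m\bar z\chi E\,dz\big)\wedge\alpha .
\]
This form vanishes in $G'$. On $H'$, $\alpha$ is a multiple of $d\overline{z^*}$, so the term with $\db V_R$ in \eqref{dE} drops out, and the right-hand side equals $E(m\chi\beta+d\chi)\wedge\alpha$. By the first limit in \eqref{l2},
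\[
\|r_1\|_\psi^2\leq C|p|^2_\sigma\int_{G'}(m^2|\delta|^2+1)e^{-mV_R}dt\,d\theta\leq o(1)|p|_\sigma^2 .
\]
Lemma \ref{dbar} now provides $u_p$.
\end{proof}

\subsection{Eigenvalues}
Define $\hQ_0$ and $\hQ_1$ like $Q_0$ and $Q_1$, but integrating over $\Omega$ and $\bC\setminus\Omega$ respectively. The added region is a part of $G$ on which $w\geq1/C$. So Lemma \ref{gap} gives
\begin{equation}\label{trunc}
0\leq\hQ_\sigma-Q_\sigma\leq o(1)(\hQ_0+\hQ_1)\quad\text{on }\cF_m .
\end{equation}
By \eqref{ray}, the min-max values of $\hQ_1/\hQ_0$ are
\begin{equation}\label{nu}
\nu_l=\frac{M_1Z_0}{M_0Z_1}\cdot\frac{1-\lambda_l}{\lambda_l}.
\end{equation}
The bound on $\|u_p\|_\psi$ in Proposition \ref{edge}, together with $|E|^2=e^\psi$ in $G\cap G_R$, implies
\begin{equation}\label{small}
\hQ_0(u_p)+\hQ_1(u_p)\leq o(1)|p|_\sigma^2,\qquad|g_{u_p}|\leq o(1)|p|_\sigma\ \text{ locally uniformly}.
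\end{equation}
Taking $\gamma=\xi^{-i}$ in (a), we find for $F$ holomorphic in $X_\sigma\cup G$
\begin{equation}\label{coef}
|g_i|\leq Ce^{\eta|i|}q^{-\sigma i}Q_\sigma(F)^{1/2},\qquad i\in\mathbb Z .
\end{equation}

\begin{proposition}\label{ladder}
For every fixed $j\in\mathbb Z$ we have $\nu_{k+j}\to q^{2j}$.
\end{proposition}
\begin{proof}
We first sharpen \eqref{coef}. Let $F$ be holomorphic in $X_0\cup G$ and $x=\sum_{i\leq j}|g_i|^2q^{2i}$. The function $\gamma=\sum_{i\leq j}\overline{g_i}q^{2i}\xi^{-i}$ satisfies $[g_F,\gamma]=x$, $\|\gamma\|_0^2\leq q^{2j}x$ and $|\gamma|_0^2\leq Cx$. So (a) gives the first of the inequalities
\begin{equation}\label{bessel}
\sum_{i\leq j}|g_i|^2q^{2i}\leq(q^{2j}+o(1))Q_0(F),\qquad\sum_{i\geq j}|g_i|^2\leq(q^{-2j}+o(1))Q_1(F).
\end{equation}
The second one, for $F$ holomorphic in $X_1\cup G$, follows in the same way with $\gamma=\sum_{i\geq j}\overline{g_i}\xi^{-i}$.

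Next, let $\cI_j$ be the space of functions $F$ holomorphic in $X_0\cup G$ such that $g_i=0$ for $i>j$. Glue the Jordan domain $X_0\cup G$ to the disc $\{1<|\xi|\leq\infty\}$ by means of $\Phi$. The result is a compact Riemann surface of genus zero. The pairs $(F,\xi^{-j}g_F)$, $F\in\cI_j$, are exactly the holomorphic sections of the line bundle with transition function $\Psi\Phi^j$. The degree of this bundle is the winding number $k-1+j$. By the Riemann--Roch theorem, for large $R$,
\begin{equation}\label{RR}
\dim\cI_j=k+j .
\end{equation}

\emph{Upper bound.} Let $F\in\cI_j$. Then $p=g_F$ is holomorphic for $|\xi|>1$, and $|p|_1^2\leq CQ_0(F)$ by \eqref{coef}. Extend $F$ to $X_1$ by the function $\Psi_p$ given by (b) with $\sigma=1$, and subtract $u_p$. We obtain $\widetilde F\in\cF_m$, linear in $F$. By (b), \eqref{small} and \eqref{bessel},
\[
Q_0(\widetilde F)=(1+o(1))Q_0(F),\qquad Q_1(\widetilde F)\leq(q^{2j}+o(1))Q_0(F).
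\]
So the functions $\widetilde F$ form a space of dimension $k+j$. On it $\hQ_1\leq(q^{2j}+o(1))\hQ_0$, by \eqref{trunc}. Hence $\nu_{k+j}\leq q^{2j}+o(1)$.

\emph{Lower bound.} Let $\Pi$ be the projection of a Laurent series onto the powers $i\geq j$, and let $\|\cdot\|_*$ be the $L^2$ norm on the circle $|\xi|=\sqrt q$. If $p=\Pi p$, then $|p|_0\leq C\|p\|_*$. We use (b) with $\sigma=0$. By \eqref{small}, the operator $p\mapsto\Pi g_{u_p}$ has norm $o(1)$ with respect to $\|\cdot\|_*$. So for $F\in\cF_m$ the equation
\[
p=\Pi g_F+\Pi g_{u_p}
\]
has a unique solution, linear in $F$. By \eqref{coef}, $\|p\|_*\leq2\|\Pi g_F\|_*\leq CQ_1(F)^{1/2}$.

The equation shows that $p$ is holomorphic for $0<|\xi|<q$. Thus $\Psi_p$ extends to all of $G$ as $\Psi\,p(\Phi)$, and the equation says that
\[
F-\Psi_p+u_p\in\cI_{j-1}.
\]
By \eqref{RR}, this function vanishes for all $F$ in a subspace of $\cF_m$ of codimension at most $k+j-1$. For such $F$, (b), \eqref{small} and \eqref{bessel} give
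\[
Q_0(F)^{1/2}\leq\|\Pi g_F\|_0+o(1)\|p\|_*\leq(q^{-j}+o(1))Q_1(F)^{1/2}.
\]
The subspace meets the span of $F_1,\dots,F_{k+j}$ non-trivially. By \eqref{trunc}, $\nu_{k+j}\geq q^{2j}-o(1)$.
\end{proof}

\subsection{Eigenfunctions}
\begin{proof}[Proof of Theorem \ref{main}]
Since $q>1$, Proposition \ref{ladder} with $j=-1,0,1$ shows that $\lambda_k$ is simple for large $R$. Part (i) follows from $\nu_k\to1$ and \eqref{nu}, because
\[
\frac{e^{-mc_R}/m}{\sqrt{\pi/(2m)}}=\frac{\sqrt2}{\pi R}\,e^{-\pi R^2c_R}.
\]

Extend $\Psi$ to both $X_0$ and $X_1$ by Proposition \ref{edge}(b) with $p=1$, and subtract the two corrections. We obtain $F^\circ\in\cF_m$ with $\hQ_\sigma(F^\circ)\leq1+o(1)$ for $\sigma=0,1$, and $g_{F^\circ}\to1$ locally uniformly.

By (a), the functional $L(F)=[g_F,1]$ has norm at most $1+o(1)$ with respect to each of the inner products $\hQ_\sigma$ on $\cF_m$. Also $L(F^\circ)\to1$. If $L_\sigma$ represents $L$ in the completion of $(\cF_m,\hQ_\sigma)$, then
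\[
\hQ_\sigma(L_\sigma-F^\circ)=\hQ_\sigma(L_\sigma)-2\operatorname{Re}L(F^\circ)+\hQ_\sigma(F^\circ)\leq o(1).
\]
Hence $\hQ_\sigma(F^\circ)\to1$ and, with $\hQ=\hQ_0+\hQ_1$,
\[
|\hQ_1(F,F^\circ)-\hQ_0(F,F^\circ)|\leq o(1)\,\hQ(F)^{1/2},\qquad F\in\cF_m .
\]
In the Hilbert space $(\cF_m,\hQ)$, the form $\hQ_1-\hQ_0$ is diagonal in the orthogonal basis $(F_l)$, with eigenvalues $(\nu_l-1)/(\nu_l+1)$. By Proposition \ref{ladder}, these stay away from $0$ for $l\neq k$. So there is a multiple $F^\sharp$ of $F_k$ such that
\begin{equation}\label{close}
\hQ(F^\sharp-F^\circ)\to0 .
\end{equation}

Let $\sigma$ be the index with $X_\sigma=K$. Since $Z_{1-\sigma}=o(Z_\sigma)$, the squared norm of $F^\sharp$ in $\cF_m$ is $(1+o(1))2\pi Z_\sigma/M_\Gamma$. Thus
\[
\rho_k=(1+o(1))\frac{M_\Gamma}{2\pi Z_\sigma}|F^\sharp|^2\gw,\qquad\frac{M_\Gamma}{2\pi Z_\sigma}=\frac{M_\Gamma R}{\sqrt2\,\pi},
\]
where the factor $1+o(1)$ does not depend on $z$. Part (ii) follows from \eqref{close}, \eqref{trunc}, \eqref{small} and Proposition \ref{edge}(c). The upper bound in (iii) follows from Lemma \ref{gap}.

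By \eqref{close} and \eqref{coef}, $g_{F^\sharp}\to1$ locally uniformly in $\{e^\eta<|\xi|<qe^{-\eta}\}$. That is, $F^\sharp=\Psi(1+o(1))$ in the corresponding part of $G$. As $\eta$ can be taken arbitrarily small, this proves the formula in (iii). It also proves (iv), by the argument principle, since $\Psi$ has winding number $k-1$.
\end{proof}

\section{The First Eigenfunctions}

We now let $\Omega$ be convex and keep $k$ fixed. The free boundary then reduces to a point.

We first check the assertion on $v$ made in the introduction. By Makar-Limanov's theorem \cite{ML}, $\sqrt v$ is concave, so $2vv_{xx}\leq v_x^2$ in every system of Cartesian coordinates. Suppose that the origin is a degenerate maximum point. After a rotation, $v=c-2y^2+h$, with $h$ harmonic and vanishing to some order $d\geq3$. This order is finite, because $\Omega$ is bounded. Then $v_x^2=O(|z|^{2d-2})$, while the leading term of $v_{xx}$ is a non-zero harmonic polynomial of degree $d-2\geq1$, which changes sign. This is a contradiction. So the maximum points are non-degenerate, and by concavity there is only one.

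We also need the norm $\|\cdot\|_{w_0}$ of $h_j$ in $L^2(e^{-w_0}dA)$. In $\cF_1$ the operator $T=\partial-\kappa z$ annihilates $e^{\kappa z^2/2}$. Its adjoint is $T^*=z-\bar\kappa\partial$, and $[T,T^*]=1-|\kappa|^2$. Hence $(T^*)^je^{\kappa z^2/2}=(1-|\kappa|^2)^jh_je^{\kappa z^2/2}$, and
\begin{equation}\label{herm}
\|h_j\|_{w_0}^2=\pi\,j!\,(1-|\kappa|^2)^{-j-1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{first}]
The function $w=c-v$, extended by $c$, solves \eqref{obst} with $S=\Omega$ and $K=\{0\}$. We take $w_R=w$. Let $E$ be holomorphic in $\Omega$ with $|E|^2=e^\psi$ and $E(0)=1$. Let $D_n$ be the exponential of a polynomial, with $D_n(0)=1$, such that $\log|D_n|^2$ is the $n$-th Fej\'er mean of $\log(N_\Omega/M_\Omega)$ on the unit circle. Define $\Psi$ and $g_F$ as before. If $F$ is holomorphic in $\Omega$, then $g_F=\sum_{i\geq1}g_i\xi^i$. Put
\[
I(F)=\int_\Omega|F|^2\gw dA,\qquad Q(F)=\frac{M_\Omega me^{mc}}{2\pi}\int_{\bC\setminus\Omega}|F|^2\gw dA .
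\]
The proofs of Lemmas \ref{gap}--\ref{layer}, and that of Proposition \ref{edge} at the edge $\partial\Omega$, do not use the shape of $K$. So (a), (b) and the second estimate in \eqref{small} hold for the form $Q$ and a collar of the unit circle. In particular,
\begin{equation}\label{coef2}
|g_i|\leq Ce^{\eta i}Q(F)^{1/2}\quad(i\geq1),\qquad|g_k|\leq(1+o(1))Q(F)^{1/2}.
\end{equation}

Let $\epsilon=1/(r\sqrt m)$ and $P_F(\zeta)=\sum_{i=1}^kg_i\epsilon^i\zeta^{i-1}$. We claim that, for $F\in\cF_m$,
\begin{equation}\label{blow}
\Big\|\frac1{\sqrt m}(F\chi_\Omega)\Big(\frac\zeta{\sqrt m}\Big)-P_F\,e^{\kappa\zeta^2/2}\Big\|\leq o(1)\Big(\|P_F\|_{w_0}+\epsilon^kQ(F)^{1/2}+I(F)^{1/2}\Big),
\end{equation}
with the norm of $L^2(e^{-|\zeta|^2}dA)$ on the left. Indeed, $F=ED_n(\Phi)\Phi'\sum_{i\geq1}g_i\Phi^{i-1}$. At $z=\zeta/\sqrt m$ we have $E\to e^{\kappa\zeta^2/2}$, $D_n(\Phi)\to1$ and $\Phi/\epsilon\to\zeta$. On a small fixed disc around $z=0$ we have $w\geq|z|^2/C$. There, by dominated convergence, the first $k$ terms give $P_Fe^{\kappa\zeta^2/2}$ with an error $o(1)\|P_F\|_{w_0}$. By \eqref{coef2}, the remaining terms contribute $O(\epsilon^{k+1})Q(F)^{1/2}$. By Lemma \ref{gap}, the rest of $\Omega$ contributes at most $e^{-m/C}(I(F)+Q(F))^{1/2}$. This proves \eqref{blow}, and hence
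\begin{equation}\label{I}
I(F)^{1/2}=(1+o(1))\|P_F\|_{w_0}+o(\epsilon^k)\,Q(F)^{1/2}.
\end{equation}

Put $\Lambda=\epsilon^{2k}\|h_{k-1}\|_{w_0}^2$. The functions $F$ for which $P_F$ is a multiple of $h_{k-1}$ form a subspace of codimension at most $k-1$. On it $\|P_F\|_{w_0}^2=\Lambda|g_k|^2$. So $I\leq(1+o(1))\Lambda Q$ there, by \eqref{coef2} and \eqref{I}.

Conversely, let $p=\sum_{i=1}^kp_i\xi^i$. Extend $\Psi\,p(\Phi)$ outside $\Omega$ by $\Psi_p$ and subtract $u_p$. The resulting $F\in\cF_m$ has $g_i=p_i+o(1)\max_l|p_l|$ for $i\leq k$. Thus these functions form a space of dimension $k$, on which $Q(F)\leq(1+o(1))\sum_{i\leq k}|g_i|^2$. Since $h_{k-1}$ has minimal norm among monic polynomials of its degree, $\Lambda|g_k|^2\leq\|P_F\|_{w_0}^2$. For $i<k$ we have $\Lambda|g_i|^2\leq C\epsilon^2\|P_F\|^2_{w_0}$. By \eqref{I}, $\Lambda Q\leq(1+o(1))I$ on this space.

So the $k$-th min-max value of $Q/I$ is $(1+o(1))/\Lambda$, that is,
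\[
\frac{1-\lambda_k}{\lambda_k}=\frac{2\pi e^{-mc}}{M_\Omega\,m}\cdot\frac{(r^2m)^k}{\|h_{k-1}\|_{w_0}^2}\,(1+o(1)).
\]
By \eqref{herm}, this is the formula in the statement.

In particular, $I(F_k)\to1$ and $\epsilon^{2k}Q(F_k)\leq C$. By \eqref{blow} and \eqref{I}, the function
\[
m^{-1/2}F_k(\zeta/\sqrt m)=\pi^{-1/2}Bf_k(\zeta/\sqrt\pi)
\]
is at distance $o(1)$ in $\cF_1$ from $e^{\kappa\zeta^2/2}$ times a polynomial of degree at most $k-1$. This holds for every fixed $k$, and these functions are orthonormal. By induction on $k$, the polynomial converges to $h_{k-1}/\|h_{k-1}\|_{w_0}$ after a choice of phase.
\end{proof}

\end{document}
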